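# The hard-sphere gas at equilibrium on polynomial time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deterministic hard spheres of diameter $\varepsilon$ in three dimensions, at equilibrium in the Boltzmann–Grad scaling. For every $A$, we prove that the linearized Boltzmann equation describes the time correlations of the gas during $\varepsilon^{-A}$ mean free times, with a polynomially small error. Previous derivations reach $O(\log|\log\varepsilon|)$ mean free times. We also derive linear viscous hydrodynamics, and Brownian motion of a tagged sphere, with Knudsen number as small as a power of the volume fraction. The proof shows that kicks of size $\varepsilon^q$ do not change the statistics of the gas, although they are strong enough to erase large collision trees.

## 1. Introduction

### 1.1 Results

Spheres of diameter $\varepsilon$ move freely and collide elastically on $\mathbb T_\Lambda=(\mathbb R/\Lambda\mathbb Z)^3$, with $\Lambda\ge1$. Let $M$ be the standard Maxwellian and put
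$$m(dz)=\varepsilon^{-2}M(v)\,dx\,dv,\qquad \mathsf N=\varepsilon^{-2}\Lambda^3 .$$
The initial configuration $\eta$ has the invariant Gibbs law $P$: a Poisson process of intensity $m$, conditioned to have no overlap. The mean free time is of order $1$, the volume fraction of order $\varepsilon$, and the Knudsen number of order $1/\Lambda$.

With $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$, the linearized collision operator is
$$Lh(v)=\int ((v-v_*)\cdot\omega)_+M(v_*)\,[h(v')+h(v_*')-h(v)-h(v_*)]\,dv_*\,d\omega .$$
The linear Boltzmann operator $L_0$ keeps only $h(v')-h(v)$ in the bracket. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(m/\mathsf N)$. Products and covariances are conjugate linear in the first argument. For $k\in(2\pi/\Lambda)\mathbb Z^3$ let
$$\zeta^k_t(h)=\mathsf N^{-1/2}\sum_i e^{ik\cdot x_i(t)}h(v_i(t)).$$

**Theorem 1.** For every $A$ there is $\alpha>0$ with the following property. Let $g,h\in C^1(\mathbb R^3)$ have polynomially bounded gradients. For $\varepsilon$ small enough,
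$$\Big|\operatorname{Cov}\big(\zeta^k_0(g),\zeta^k_t(h)\big)-\big\langle g,e^{t(L+ik\cdot v)}h\big\rangle\Big|\le\varepsilon^\alpha$$
for all $1\le\Lambda\le\varepsilon^{-\alpha}$, $|k|\le\varepsilon^{-1/2}$ and $0\le t\le\varepsilon^{-A}$.

Different Fourier modes are uncorrelated. So, by density, the convergence theorem of Bodineau, Gallagher, Saint-Raymond and Simonella [4] for $L^2$ test functions holds in dimension three uniformly on $[0,\varepsilon^{-A}]$.

Combining Theorem 1 with the small-$k$ spectral expansion of $L+ik\cdot v$ [9] gives the following.

**Corollary 2.** Let $\varepsilon\to0$ and $\Lambda\to\infty$ with $\Lambda\le\varepsilon^{-\alpha}$, where $\alpha>0$ is a small constant. Fix $\tau>0$ and $0\ne p\in2\pi\mathbb Z^3$. Then $\operatorname{Cov}(\zeta_0^{p/\Lambda}(h),\zeta^{p/\Lambda}_{\Lambda^2\tau}(h))$ equals, up to $o(1)$:

- $e^{-\nu_*|p|^2\tau}$ for $h=e\cdot v$, with $e$ a unit vector orthogonal to $p$;
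- $e^{-\kappa_*|p|^2\tau}$ for $h=(|v|^2-5)/\sqrt{10}$;
- $e^{\pm i\sqrt{5/3}\,\Lambda|p|\tau-\gamma_*|p|^2\tau}$ for $h=(|v|^2/\sqrt{15}\pm v\cdot p/|p|)/\sqrt2$.

Here $\nu_*,\kappa_*,\gamma_*$ are the Chapman–Enskog viscosity, thermal diffusivity and sound attenuation.

Define the law of a tagged trajectory $x(\cdot)$ by $E^{\rm tag}F=E\sum_iF(x_i(\cdot))/E|\eta|$.

**Theorem 3.** There is $\alpha>0$ such that, as $\varepsilon\to0$ and $\Lambda\to\infty$ with $\Lambda\le\varepsilon^{-\alpha}$, the process $\tau\mapsto x(\Lambda^2\tau)/\Lambda$ converges in law in $C([0,\infty),\mathbb T_1)$ to stationary Brownian motion with generator $D\Delta$, where $D=\langle v_1,(-L_0)^{-1}v_1\rangle$.

The exponent $\alpha$ is small and we do not optimize it. We make no claim about fixed positive density, data far from equilibrium, or Gaussianity of the fluctuation field.

### 1.2 Previous results

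After Lanford's theorem [14], the linearized equation was derived for short times in [1], and for all fixed times in dimension two in [3]. In dimension $d\ge3$ it was derived in [4] for $t=o((\log|\log\varepsilon|)^{1/4})$. See [15] for another proof, and [5, 20] for Gaussian fluctuations.

Brownian motion of a tagged sphere was obtained in [2] for $\Lambda\ll(\log|\log\varepsilon|)^{1/2}$. Fougères [10] improved the rate of convergence, but not the time scale.

Deng, Hani and Ma [7] derived the nonlinear equation on the lifespan of its regular solutions. Their quantitative range, and that of the extensions [8, 12], is at most of order $\log|\log\varepsilon|$ mean free times.

In the low-density limit, polynomial times had been reached, to our knowledge, only when the background particles do not interact with each other, as in the Lorentz gas [17] and the ideal Rayleigh gas [18].

### 1.3 Method

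An observable at time $T$, expressed through the state at an earlier time, is a sum over collision trees. Trees grow exponentially in time, and a tree with $n$ particles costs $C^n$ in the estimates. This is the source of the double logarithm. We never need trees with more than $c|\log\varepsilon|$ particles, for two reasons.

1. Random kicks of size $\varepsilon^q$, with $q$ large, do not change the law of the trajectories over polynomial times (Section 2). This follows from the convexity of the spheres.
2. In an orthogonal expansion, the $L^2$ weight of the trees is the law of a branching process. Apart from a fraction $e^{-cn}$, trees with $n$ particles contain $q$ consecutive scatterings. Each scattering amplifies a kick by $1/\varepsilon$, so these trees disappear when the kicks are averaged (Section 7).

We can therefore discard large trees at every time step. By stationarity, the resulting errors add without being amplified.

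The $L^2$ duality and the integration over clustering collisions come from [4], and orthogonal expansions were used in [3]. The monotone quadratic form of Section 2 is due to Sinai and Wojtkowski; see [16]. Shadowing by Newton's method is classical [6], and shadowing in distribution was proposed for molecular dynamics by Tupper [22]. Weak noise is a well-known source of ergodicity [19]. Here it is only a device of proof.

## 2. Small kicks do not change the statistics

**Theorem 4.** For every $A\ge3$, the following holds for $q$ large enough and $\varepsilon$ small enough. Let $\mathsf N,T\le\varepsilon^{-A}$. Fix rotations $R_{i,j}$ with $\|R_{i,j}-I\|\le\sigma:=\varepsilon^q$. In the *kicked dynamics*, $v_i$ is replaced by $R_{i,j}v_i$ at each integer time $j\ge1$. Then a true trajectory $Z$ and a kicked trajectory $Z'$, both with initial law $P$ and random labels, can be coupled so that for each $t\in[0,T]$,
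$$|Z(t)-Z'(t)|\le\varepsilon^A\quad\text{with probability at least }1-\varepsilon^A .$$

*Proof.* Put $W=\varepsilon^{-A}$, $\delta=1/\lceil W^{10}\rceil$ and $J=\lceil T\rceil/\delta$. Let $\Phi$ be the true flow over time $\delta$. Write $Z=(X,U)$ for positions and velocities. By "poly" we mean a power of $1/\varepsilon$ whose exponent depends only on $A$.

*Step 1: regular orbits.* Call $Z$ regular if:

- it has at most $W^2$ particles, and $|U|\le W$;
- at most one pair is within distance $\varepsilon+4W\delta$;
- for such a pair, with relative position $x$ and relative velocity $u$, we have $|u|\ge\delta^2$, and each of $|x|$, $|x+\delta u|$, $\operatorname{dist}(0,x+\mathbb Ru)$ differs from $\varepsilon$ by at least $\delta^2$.

The correlation functions of $P$ are bounded by the Poisson ones, so $Z$ is irregular with probability at most $CW^6\delta^2$. By stationarity, all $Z_j=\Phi^jZ_0$ with $0\le j\le J$ are regular, except with probability $CW^{-3}$. We then call the orbit $\mathbf Z=(Z_j)$ regular.

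On the ball of radius $\delta^6$ about a regular point, $\Phi$ is either free motion throughout, or motion with one collision of a fixed pair. In the second case the collision time solves a quadratic equation with discriminant at least $1/\mathrm{poly}$. So the first two derivatives of $\Phi$ are bounded by poly. From a regular point, no collision occurs before time $\delta^2/2W$.

*Step 2: the linearized boundary value problem.* Near a regular orbit define
$$G_R(Y_0,\dots,Y_J)=\big((Y_{j+1}-\mathbf R_j\Phi Y_j)_{j<J},\ X(Y_0),\ X(Y_J)\big).$$
Here $\mathbf R_j$ is the kick if $(j+1)\delta$ is an integer, and the identity otherwise. Let $G_I$ be the same map without kicks. We claim that
$$\|DG_I(\mathbf Z)^{-1}\|\le\mathrm{poly}.\tag{1}$$

For a tangent vector $\xi=(\dot X,\dot U)$ put $\mathcal Q(\xi)=\dot X\cdot\dot U$. In free flight, $d\mathcal Q/dt=|\dot U|^2$. At a collision $\dot X$ is reflected, and $\mathcal Q$ jumps by $2|U\cdot\mathbf n|\,\mathrm{II}(y,y)$. Here $\mathbf n$ and $\mathrm{II}$ are the normal and second fundamental form of the convex cylinder $\{|x_i-x_{i'}|\le\varepsilon\}$, and $y$ is the variation of the collision point. The jump is nonnegative.

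Suppose $\xi_{j+1}=D\Phi(Z_j)\xi_j+f_j$, with $|f_j|,|\dot X_0|,|\dot X_J|\le1$. Let $S=\max|\xi_j|$, and let $\mathcal E$ be the sum over all steps of $\int|\dot U|^2dt$. Monotonicity of $\mathcal Q$ gives
$$\mathcal E\le 2S+J(2S+1).$$
Conversely, $|\dot X_j|\le1+J+\sqrt{J\delta\mathcal E}$ for all $j$, and $|\dot U_j|^2\le2W\delta^{-2}\mathcal E$ for $j<J$. Also $|\xi_J|\le\mathrm{poly}\,|\xi_{J-1}|+1$. Hence $S\le\mathrm{poly}\,(1+\sqrt S)$, so $S\le\mathrm{poly}$. The matrix $DG_I$ is square, and (1) follows.

*Step 3: the coupling.* Near $\mathbf Z$ we have $\|G_R-G_I\|_{C^1}\le\mathrm{poly}\cdot\sigma$. Take $q$ large. By (1) and the inverse function theorem, both maps are injective on a ball of radius $1/\mathrm{poly}$ about $\mathbf Z$. This ball contains a unique $\mathbf Z'$ with $G_R(\mathbf Z')=G_I(\mathbf Z)$, and $|\mathbf Z'-\mathbf Z|\le\mathrm{poly}\cdot\sigma$. Thus $\mathbf Z'$ is a kicked orbit with the same initial and final positions as $\mathbf Z$.

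The map $\Theta:Z_0\mapsto Z_0'$ is injective. Indeed, two regular orbits with the same image are $\mathrm{poly}\cdot\sigma$ close and have the same value of $G_I$.

Locally, $\Theta$ is the restriction of a diffeomorphism. By block elimination, $|\det DG_R|=|\det\partial(X_0,X_J)/\partial Z_0|$ along kicked orbits, and likewise for $G_I$. The dimension is at most poly, so
$$|\det D\Theta|=\frac{|\det DG_I(\mathbf Z)|}{|\det DG_R(\mathbf Z')|}=1+O(\mathrm{poly}\cdot\sigma).$$
The Gibbs densities at $Z_0$ and $Z'_0$ also have ratio $1+O(\mathrm{poly}\cdot\sigma)$. Therefore the image under $\Theta$ of $P$, restricted to regular orbits, is within $CW^{-3}$ of $P$ in total variation.

We can thus couple so that $Z_0'=\Theta Z_0$, except with probability $CW^{-3}$. For a given $t$, both trajectories are free during the step containing $t$, except with a further probability $CW^3\delta$. The theorem follows. ∎

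## 3. Reduction to the kicked gas

Fix $A\ge20$, and $q\ge A+2$ as in Theorem 4. Let $T\le\varepsilon^{-A}$ and $\Lambda\le\varepsilon^{-1/3}$, so that $\mathsf N\le\varepsilon^{-3}$. Put $\ell=|\log\varepsilon|$.

From now on each particle carries independent *marks*: a uniform phase $\vartheta\in\mathbb R/2\pi\mathbb Z$, and rotations $(R_j)_{j\in\mathbb Z}$, each Haar distributed on $\{\|R-I\|\le\sigma\}$. We include the marks in $z$ and their law in $m$. Collisions do not affect marks. At each integer time $j$, every particle receives the kick
$$(x,v,\vartheta)\mapsto(x,R_jv,\vartheta+k_j\cdot x),$$
where the $k_j\in(2\pi/\Lambda)\mathbb Z^3$ are given. The phases serve only to follow a tagged particle. The marked configuration $\eta_t$, taken right continuous, evolves deterministically and has law $P$ at all times.

We use two families of test functions $h_t$, $0\le t\le T$:

- **(P1)** All $k_j$ vanish, and $h_t=e^{ik\cdot x}e^{(T-t)(L+ik\cdot v)}h$, with $h,k$ as in Theorem 1.
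- **(P2)** $\sum|k_j|\le\varepsilon^{-1/2}$, and $h_t=e^{i\vartheta}\,\mathbf E_{t,x,v}\exp\big(i\sum_{t<j\le T}k_j\cdot x(j)\big)$. The expectation is for the Markov process with generator $v\cdot\nabla_x+L_0$.

In both cases $-\partial_th_t=(v\cdot\nabla_x+L)h_t$ between integer times, where $L$ also averages over the phase of the collision partner. At integer times, $h_{j-}(x,v,\vartheta)=h_j(x,v,\vartheta+k_j\cdot x)$. Moreover, for every $\gamma>0$ and $\|R-I\|\le\sigma$,
$$|h_t|+\varepsilon^{1/2}|\nabla_xh_t|\le C_\gamma e^{\gamma|v|^2},\qquad \|h_t(x,Rv,\vartheta)-h_t\|\le\varepsilon.\tag{2}$$

The first bound is clear for (P2). For (P1), write $L=-\nu_0+K$, with $\nu_0$ the collision frequency, and put $|h|_\gamma=\sup|h|e^{-\gamma|v|^2}$. Grad's estimates [11, Lemma 3] give $|(1+|v|)Kh|_\gamma\le C_\gamma|h|_\gamma$ for $0<\gamma\le1/4$, and show that $K$ maps $L^2(M)$ to $L^\infty_{\rm loc}$. Hence $|Kh/\nu_0|_\gamma\le\frac12|h|_\gamma+C_\gamma\|h\|$. Duhamel's formula and the $L^2$ contraction property then give the bound, uniformly in $t$ and $k$.

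For the second bound, rotating $v$ amounts to rotating the final datum and the wave vectors. By Duhamel's formula this changes $h_t$ by at most $C\sigma(1+T\varepsilon^{-1/2})$.

**Proposition 5.** There is $b=b(q)\in(0,1/100)$ with the following property. Let $g(x,v,\vartheta)$ be bounded by a fixed polynomial in $|v|$, and for the kicked gas put
$$\mathcal C=\mathsf N^{-1}\operatorname{Cov}\Big(\sum_{z\in\eta_0}g(z),\sum_{z\in\eta_T}h_T(z)\Big).$$
For $\varepsilon$ small enough:

1. $|\mathcal C-\langle g,h_0\rangle|\le(1+T)\varepsilon^b$.
2. If $t\in[0,T-\ell^2]$ is an integer and $\|h_s\|\le\varepsilon$ for $t\le s\le t+\ell^2$, then $|\mathcal C|\le(1+T-t)\varepsilon^b$.

**Proof of Theorem 1.** Take $\alpha=b/7$, and call the final time $T$. All speeds at times $0$ and $T$ are at most $\ell$, except with superpolynomially small probability. The fields have fourth moments $O(\mathsf N^2)$. So by Theorem 4, applied conditionally on the rotations, the kicks change the covariance by at most $\varepsilon$.

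For $T\le t_*:=\Lambda^2\ell^3$, apply part 1 with (P1).

For $T>t_*$ we use the classical bounds [9, 23]: $\|e^{s(L+ik\cdot v)}\|\le Ce^{-cs\min(1,|k|^2)}$, and $\|e^{sL}\|\le e^{-cs}$ on $(\ker L)^\perp$. If $k\ne0$ or $h\perp\ker L$, then $\|h_0\|\le\varepsilon$ and part 2 applies with $t=\lfloor T-t_*\rfloor$. If $k=0$ and $h\in\ker L$, the field is conserved by the true dynamics, and the case $T=0$ suffices. Linearity in $h$ finishes the proof. ∎

**Proof of Theorem 3.** Take $A=20$ and $\alpha=b/7$. Use (P2) with $g=e^{i\vartheta-ik_0\cdot x}$. Averaging over the initial phases gives
$$\mathcal C=\mathsf N^{-1}E\sum_i\exp\Big(i\sum_{0\le j\le T}k_j\cdot x_i(j)\Big),$$
and $E|\eta|=\mathsf N(1+O(\varepsilon))$. Fix a trigonometric polynomial in the values of $x/\Lambda$ at finitely many integer times of size $O(\Lambda^2)$. By part 1 and Theorem 4, its tagged expectation is within $C\Lambda^2\varepsilon^b\le C\Lambda^{-4}$ of its expectation for the stationary Markov process.

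The operator $L_0$ has a spectral gap. The Markov process therefore satisfies the invariance principle with coefficient $D$, and $\mathbf E|\int_0^tv|^4\le Ct^2$; see [2, §6]. This gives convergence of the finite-dimensional distributions.

The fourth power of the distance on $\mathbb T_1$ is comparable to a trigonometric polynomial. Hence, for integers $s,t=O(\Lambda^2)$,
$$E^{\rm tag}\operatorname{dist}(x(t)/\Lambda,x(s)/\Lambda)^4\le C|t-s|^2\Lambda^{-4}.$$
For $|t-s|\le1$ the same bound follows from stationarity of the velocity. So it holds for all real $s,t=O(\Lambda^2)$, and Kolmogorov's criterion gives tightness. ∎

The rest of the paper proves Proposition 5.

## 4. Static estimates

**Conventions.** Small constants $c_0$ and $b$ will be chosen at the end. Put
$$V=2\sqrt\ell,\qquad n=\lfloor c_0\ell\rfloor,\qquad H=1/\lceil\varepsilon^{-b}\rceil,\qquad r_0=\lceil30/b\rceil .$$
We write $X\lesssim Y$ if $X\le C^n\varepsilon^{-o(1)}Y$. Here $C$ depends only on $q$, and $o(1)\to0$ as $\varepsilon\to0$ with all constants fixed. A random variable is *negligible* if $E|X|\lesssim\varepsilon^{20}$. Put $h^V=h\mathbf 1_{|v|\le V}$. By (2),
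$$|h_t^V|\le\varepsilon^{-o(1)},\qquad\|h_t-h_t^V\|\le\varepsilon^{1-o(1)}.$$

The letter $\xi$ denotes a finite set of marked particles, with overlaps allowed, and $\xi\xi'$ denotes a union. Let $\lambda=\sum_{p\ge0}m^{\otimes p}/p!$. For a function $\psi(\xi)$ define
$$\mathsf S\psi(\eta)=\sum_{\xi\subset\eta}\psi(\xi),\qquad\psi_z(\xi)=\psi(\xi z),\qquad a\psi=\int\psi_z\,m(dz),\qquad\mathsf I\psi=\mathsf Se^{-a}\psi.$$
Thus $\mathsf I\psi$ is the compensated Poisson integral, and under the Poisson law $E|\mathsf I\psi|^2=\int|\psi|^2d\lambda$.

The *degree* of $\psi$ is the largest $|\xi|$ in its support. The value $\psi(\emptyset)$ does not affect covariances, and the norms $\|\psi\|_p$ of $L^p(\lambda)$ are taken over $\xi\neq\emptyset$. We also use
$$\|\psi\|_*=\sup_{\xi\ne\emptyset}\int|\psi(\xi\xi')|\,\lambda(d\xi').$$
Then $\|\psi\|_\infty\le\|\psi\|_*$ and $\|\psi\|_1\le\mathsf N\|\psi\|_*$. Fixing a close pair gives
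$$\int|\psi|\,\mathbf 1(\text{two points within distance }r)\,d\lambda\le C\mathsf N\varepsilon^{-2}r^3\|\psi\|_*.\tag{3}$$
Call $\psi$ *tame* if its degree is at most $2n$ and $\|\psi\|_*\lesssim1$. In that case $e^{-a}\psi$ is tame too, since $\|e^{-a}\psi\|_*\le4^n\|\psi\|_*$.

We need three facts about $P$. First, $E\,\mathsf S\psi=\int\psi\rho\,d\lambda$, where $\rho(\xi)$ is the probability that $\xi\eta$ has no overlap. Thus
$$0\le1-\rho(\xi)\le C|\xi|\varepsilon+\mathbf 1(\xi\text{ has an overlap}).\tag{4}$$
Second, define the subprobability measure
$$Q(dz,d\eta)=\mathsf N^{-1}\mathbf 1(\eta z\text{ has no overlap})\,m(dz)P(d\eta).$$
Then $E\sum_{z\in\eta}X(z,\eta\setminus z)=\mathsf N\int X\,dQ$. Third, with $D_zX(\eta)=X(\eta z)-X(\eta)$,
$$\operatorname{Var}X\le2\mathsf N\int|D_zX|^2dQ.\tag{5}$$
This is the Poincaré inequality for a repulsive gas [13]. The birth-and-death dynamics has spectral gap at least one minus the $m$-measure of an exclusion ball, which here is $1-4\pi\varepsilon/3$.

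**Lemma 6.** Let $\phi$ be tame.

1. $\operatorname{Var}(\mathsf I\phi)\le4n\|\phi\|_2^2+\mathrm{err}$, with $\mathrm{err}\lesssim\mathsf N\varepsilon$.
2. If $g$ is a one-particle function with $|g|\lesssim1$, then $|\operatorname{Cov}(\mathsf Sg,\mathsf I\phi)-\int\bar g(z)\phi(\{z\})\,m(dz)|\lesssim\mathsf N\varepsilon$.
3. $E(\mathsf S|\phi_z|)^p\le4^{np^2}\|\phi\|_*^p$ for all $z$ and all integers $p\ge1$.

*Proof.* Put $\psi=e^{-a}\phi$. Then $D_z\mathsf I\phi=\mathsf S\psi_z=\mathsf I\phi_z$.

(1) Expanding the square gives $\mathsf N\int|D_z\mathsf I\phi|^2dQ=\int\chi\rho\,d\lambda$, where
$$\chi(\xi)=\sum_{\xi_1\cup\xi_2=\xi}|\xi_1\cap\xi_2|\,\overline{\psi(\xi_1)}\,\psi(\xi_2).$$
We have $\|\chi\|_*\lesssim1$. Indeed, the fixed set meets $\xi_1$, say. Since $\xi_1\cap\xi_2\ne\emptyset$, we can integrate first over the free points of $\xi_2\setminus\xi_1$, and then over those of $\xi_1$. By (3) and (4), replacing $\rho$ by $1$ costs $\lesssim\mathsf N\varepsilon$. The Poisson isometry gives $\int\chi\,d\lambda=\int|\xi||\phi|^2d\lambda$. Now use (5).

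(2) Let $G(\eta)=\int g(z)\mathbf 1(\eta z\text{ has no overlap})\,m(dz)$. The covariance equals
$$\iint\bar g(z)\,\psi(\xi z)\rho(\xi z)\,\lambda(d\xi)\,m(dz)+\operatorname{Cov}(G,\mathsf I\phi).$$
Replacing $\rho$ by $1$ costs $\lesssim\mathsf N\varepsilon$ and gives the main term, because $e^a\psi=\phi$. Since $|D_zG|\lesssim\varepsilon$, we have $\operatorname{Var}G\lesssim\mathsf N\varepsilon^2$. By (1), $\operatorname{Var}(\mathsf I\phi)\lesssim\mathsf N$.

(3) Expand the power. For each successive subset, choose its intersection with the preceding ones, in at most $4^{np}$ ways, and integrate over its new points using $\rho\le1$. ∎

## 5. Branchings

### 5.1 The ideal evolution

Let $B=((v-v_*)\cdot\omega)_+\mathbf 1_{|v-v_*|\le3V}$. For a particle $z$ with position $x$ and velocity $v$, let $\beta_z$ be the measure $B\,M(v_*)\,dv_*\,d\omega$ on particles $z_*$ with position $x+\varepsilon\omega$, velocity $v_*$ and fresh marks. Its mass $\nu(v)$ is at most $3\pi V$, and $\nu(v)\asymp1+|v|$ for $|v|\le V$. Put $\Sigma(\xi)=\sum_{z\in\xi}\nu(v)$.

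Let $z',z_*'$ be the same two particles with scattered velocities. We call $z',z'_*,z,z_*$ the four *outcomes* of the contact. With $\xi^\circ$ denoting the particles of $\xi$ not involved, put
$$\Delta\psi=\psi(\xi^\circ z')+\psi(\xi^\circ z_*')-\psi(\xi^\circ z)-\psi(\xi^\circ z_*),$$
$$\mathcal A\psi(\xi)=\sum_{\{z,z_*\}\subset\xi}\delta(|x-x_*|-\varepsilon)\,B\,\Delta\psi,\qquad \mathbb L\psi(\xi)=\sum_{z\in\xi}\int\Delta\psi\,\beta_z(dz_*).$$
Write $\mathbb L=-\Sigma+\mathbb K$.

There is a second description of $\mathcal A$. A *branching* of a particle $y$ at $(x,v)$, with parameters $(\omega,v_*)$ and fresh marks, replaces $y$ by an incoming pair in one of two ways:

- *virtual*: $(x,v)$ and $(x+\varepsilon\omega,v_*)$, with sign $-$;
- *real*: $(x,v')$ and $(x-\varepsilon\omega,v_*')$, with sign $+$.

In both cases the first particle keeps the marks of $y$, and $y$ is one of the four outcomes of the pair. The other three outcomes have velocities $v_*,v',v_*'$. By the usual collision symmetries, $\mathcal A\psi\,d\lambda$ is the signed image of $\psi(\xi)\lambda(d\xi)\sum_{y\in\xi}\beta_y$ under these two branchings.

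Let $\mathcal D=\sum v\cdot\nabla_x$. Define $\mathcal V_s=e^{s(\mathcal D+\mathcal A)}$ and $\mathcal W_s=e^{s(\mathcal D+\mathbb L+\mathcal A)}$ by their Duhamel series around free transport, in which overlaps are ignored.

**Lemma 7.** Let $s\le H$, and let $\psi$ be tame of degree at most $n+r_0+1$.

1. In either series, the sum of the terms with at most $r_0$ factors $\mathcal A$ increases each of $\|\cdot\|_1$, $\|\cdot\|_\infty$, $\|\cdot\|_*$ by at most a factor $\varepsilon^{-o(1)}$.
2. The terms with $r$ factors $\mathcal A$ have $\|\cdot\|_1\lesssim\mathsf N(CHV)^r$. Those with $r>r_0$ give negligible contributions to $\mathsf S$ and $\mathsf I$.
3. $\mathsf S\mathcal V_se^{-a}\psi=\mathsf I\mathcal W_s\psi$.

Statements 1 and 2 remain true if signs are changed or some branchings are omitted.

*Proof.* Free transport preserves all three norms. In degree $p\le2n$, the operators $\mathbb L$ and $\mathbb K$ are bounded by $CVp$ in each of them, and
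$$\Big\|\int_0^se^{(s-u)\mathcal D}\mathcal A\psi_u\,du\Big\|\le Cp^2\sup_u\|\psi_u\|.$$
For $\|\cdot\|_\infty$, this holds because each pair has at most one incoming contact during time $H$. For $\|\cdot\|_*$, the same argument treats pairs of fixed particles. A pair containing an integrated particle gives an integral against $du\,\beta_z$, and these pairs contribute at most $CHVp$ in total.

In total variation, both $\mathcal A$ and $\mathbb L$ have norm at most $CVp$ in any degree $p$. Summing over time-ordered integrals gives (1). It also bounds the terms with $r$ factors $\mathcal A$ by
$$e^{CHV(p+r)}\frac{(CHV(p+r))^r}{r!}\|\psi\|_1\le C^p(CHV)^r\|\psi\|_1.$$
Since $H^{r_0}\le\varepsilon^{30}$ and $E|\mathsf I\chi|\le\int2^{|\xi|}|\chi|\,d\lambda$, this gives (2).

Direct computation gives $[a,\mathcal D]=0$ and $[a,\mathcal A]=\mathbb L$. Stationarity of $M$ gives $[a,\mathbb L]=0$. Hence $e^a\mathcal Ae^{-a}=\mathcal A+\mathbb L$, which is (3). All series converge absolutely by the bound above. ∎

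### 5.2 Admissible branchings

A *reduction* of a configuration from time $t$ is a forward evolution in which the particles move freely, with their kicks, and each pair that comes into contact is replaced by one of its four outcomes. We exclude simultaneous contacts.

Let $\mathcal T_t(\xi)$ consist of the following paths, keeping only those with speed at most $V$:

- on $[t,t+2\ell^2]$, the path of the last survivor in any reduction of any nonempty subset of $\xi$ to one particle;
- on $[t-2\ell^2,t]$, the straight backward path of any particle of $\xi$.

There are at most $9^{|\xi|}$ such paths. We say that $(x,w)$ *aims at* $\xi$ if $|w|\le V$ and, at some time $s$, the point $x+(s-t)w$ is within $5\varepsilon$ of one of them.

A branching of $y\in\xi$ at time $t$ is *admissible* if, with $\xi^\circ=\xi\setminus y$:

- **(a)** $|v|^2+|v_*|^2\le V^2$, $(v-v_*)\cdot\omega\ge\varepsilon$, and $\operatorname{dist}(x,\xi^\circ)\ge\varepsilon^{3/4}$;
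- **(b)** none of $(x,v_*),(x,v'),(x,v_*')$ aims at $\xi^\circ$;
- **(c)** for $u\in\{v-v_*,v'-v_*'\}$ and $|s|\le2\ell^2$, the point $su$ is at distance more than $5\varepsilon$ from $\Lambda\mathbb Z^3\setminus\{0\}$.

**Lemma 8.**

1. If $|\xi^\circ|\le2n$ and $\operatorname{dist}(x,\xi^\circ)\ge\varepsilon^{3/4}$, then (b) fails on a set of $\beta_y$-measure $\lesssim\varepsilon^{1/4}$.
2. If $\psi$ is tame, then $\int|\psi(\xi)|\sum_{y\in\xi}\beta_y(\text{not admissible})\,\lambda(d\xi)\lesssim\mathsf N\varepsilon^{1/4}$. This remains true without the cutoff in $B$, and with any fixed polynomial weight in $|v_*|$.

*Proof.* Hard-sphere scattering in dimension three is isotropic. Given $v_*$, each of $v',v_*',v'-v_*'$ is uniform on a sphere of radius comparable to $|v-v_*|$. Consequently, for each of the five vectors in (b) and (c), the event that it lies in a given slab of width $w_0$ has $\beta_y$-measure at most $CVw_0$.

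Suppose $(x,w)$ comes within $5\varepsilon$ of a path $Y$ at time $s$. Then $|s-t|\ge\varepsilon^{3/4}/3V$. So $w$ is within $CV\varepsilon^{1/4}$ of $(Y(s)-x)/(s-t)$, for a suitable lift of $Y$ to $\mathbb R^3$. On a straight piece of $Y$, this point moves along a straight line. The number of paths, pieces and lifts is $\lesssim1$, which proves (1). The same argument treats (c).

For (a), the distance condition is handled by (3). For the other two conditions, use $\int|\psi|\sum_{y\in\xi}F(y)\,d\lambda\le\|\psi\|_*\int F\,dm$ for $F\ge0$, together with $e^{-V^2/2}=\varepsilon^2$. ∎

## 6. Trees

A *tree* on $[t,T]$ begins with a root particle $y$, which branches at a time $t_1\in(t,T)$. All particles then move freely backward, undoing their kicks, and may branch again at times $t_1>t_2>\dots>t$. The *leaves* are the particles at time $t$, and the *age* is $t_1-t$.

The *tree measure* is $m(dy)\prod_i dt_i\,\beta_{y_i}$, summed over the branching particles $y_i$ and over the two types. By the two descriptions of $\mathcal A$, integrating over trees is the same as summing over trees with given leaves and then integrating the leaves against $\lambda$. The *weight* of a tree is
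$$h^V_{t_1}(y)\,e^{-\Gamma}\prod(\text{signs}),\qquad\Gamma=\int_t^{t_1}\Sigma\,ds.$$
A tree is *good* if its branchings are admissible and its age is at most $2\ell^2$. All speeds in a good tree are at most $V$.

**Lemma 9.**

1. A good tree has no contacts other than its branchings. Read forward in time, it is therefore a reduction of its leaves.
2. At most four good trees have the same leaves.
3. The sum of $e^{-\Gamma/2}$ over good trees with leaves $\xi$, restricted to $|\xi|\le2n$, is tame.

*Proof.* (1) During time $2\ell^2$, kicks change positions and velocities by $o(\varepsilon)$. For two particles, consider the most recent branching, in the backward construction, that created or deflected one of them. If the other was not involved, (b) keeps them apart. If both were involved, they separate by (a), and (c) excludes a meeting of periodic images.

(2) Two good trees with the same leaves agree, forward in time, until the first contact at which they choose different outcomes. If other particles $\xi^\circ$ remain, the outcome chosen by the second tree later meets a path of $\mathcal T(\xi^\circ)$. This contradicts (b) for the first tree. So the trees can differ only in the last outcome.

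(3) We adapt the clustering integration of [4, §4]. Fix $\xi\ne\emptyset$ and the number $p$ of added particles. Fix their velocities and marks, and the sequence of outcomes, for which there are at most $4^{2n}$ choices.

Initially $\xi$ forms one group and each added particle forms its own group. Groups merge when their members come into contact. There are exactly $p$ mergers, at times $s_1<\dots<s_p$; put $s_0=t$. Given the pairs that cause them, use the relative positions $\hat x_1,\dots,\hat x_p$ of these pairs at time $t$ as integration variables. The Jacobian is $1$.

Given $\hat x_1,\dots,\hat x_{i-1}$, the motion of each group is known, up to translation, until the $i$th merger. In particular all velocities are known. The values of $\hat x_i$ for which a given pair meets during $ds$ have measure at most $\pi\varepsilon^2|v-\tilde v|\,ds$. Multiplying by $\varepsilon^{-2}$ and summing over pairs gives at most $Cn\Sigma(s)\,ds$. Now
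$$\int_{s_{i-1}}^\infty\Sigma(s)\exp\Big(-\tfrac12\int_{s_{i-1}}^s\Sigma\Big)ds\le2 .$$
Integrating $\hat x_p,\dots,\hat x_1$ in this order therefore gives $(Cn)^p$. Finally, $\sum_p(Cn)^p/p!=e^{Cn}$. ∎

Let $\mathbf P_{t_1,y}$ be the law of the following backward branching process. The root $y$ branches at time $t_1$. After that, each particle $z$ branches at rate $2\nu$. Parameters are drawn from $\beta_z/\nu$, and a fair coin chooses the type. Given the root, the tree measure multiplied by $e^{-2\Gamma}$ is exactly $2\nu\,\mathbf P_{t_1,y}$.

For a set $\mathcal E$ of good trees, let $f^{\mathcal E}(\xi)$ be the sum of the weights of those with leaves $\xi$. Lemma 9(2) gives
$$\|f^{\mathcal E}\|_2^2\le8\int dt_1\int\nu\,|h^V_{t_1}(y)|^2\,\mathbf P_{t_1,y}(\mathcal E)\,m(dy).\tag{6}$$
It is essential that this estimate contains no factor $C^n$.

**The approximate observable.** The *grid* is $(H\mathbb Z\cap[0,T])\cup\{T\}$. Retain those good trees on $[t,T]$ which, at every grid time in $[t,t_1]$, have fewer than $n$ particles and age at most $\ell^2$. Let $f_t$ be the sum of their weights, and put
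$$\phi_t=h_t^V+f_t .$$
At a grid time $t$, the functions $\phi_t$ and $\phi_{t-}$ are tame of degree less than $n$. The difference $\phi_{t+}-\phi_t$ is the sum over the trees discarded at $t$.

## 7. Large trees are forgotten

Read a tree forward in time. Suppose a particle is present just before an integer time $s_0=j$. Suppose its next contacts occur at times $s_1<\dots<s_{q+1}<j+1$, and that it survives the first $q$ of them with scattered velocity. We use this notation:

- $v_i$ is its velocity on $(s_i,s_{i+1})$;
- $w_i$ is the incoming velocity of its $i$th partner, and $u_i=v_{i-1}-w_i$;
- $\omega_i$ is the unit vector pointing to that partner;
- $e_0=v_0$, and $e_i=2v_i-v_{i-1}-w_i$ is the outgoing relative velocity.

We call this a *chain* if, for $1\le i\le q+1$,
$$s_i-s_{i-1}\ge\kappa,\qquad|v_{i-1}|,|w_i|\le1/\kappa,\qquad u_i\cdot\omega_i\ge\kappa,\qquad|u_i\cdot e_{i-1}|\ge\kappa.\tag{7}$$

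**Lemma 10.** There are $\kappa,c>0$, depending only on $q$, with the following property. Start the branching process from a root with law proportional to $\nu\,m$. The probability that it reaches $n$ particles, with all speeds at most $V$ and without having produced a chain, is at most $Ce^{-cn}$.

*Proof.* A particle of speed at most $V$ produces a chain among its descendants within time $3$ with probability at least some $p_0(q)>0$. To see this, let it first make a virtual branching within time $1$, creating a particle of speed at most $1$. Let the new particle wait until the next integer time, and then make exactly $q+1$ branchings, all real, in the following unit interval. This event has probability bounded below, uniformly in $\varepsilon$ and in the initial speed.

The quantities required to be at least $\kappa$ in (7) vanish only on null sets of parameters. For $u_i\cdot e_{i-1}$ with $i\ge2$, this is because $e_{i-1}=v_{i-1}-v_*$, and $v_*$ is drawn after $u_i$ is known. For $i=1$ it follows from isotropy of the scattering. So a sufficiently small $\kappa$ preserves a uniform lower bound.

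Let $l=\lfloor\theta n\rfloor$, with $\theta$ a small constant. When the process has $l$ particles, their descendants evolve independently. The probability of no chain in the next three time units is thus at most $(1-p_0)^l$. It remains to show that growing from $l$ to $n$ particles takes longer than that.

While speeds are at most $V$, each new $v_*$ has conditional density at most $C(1+|v_*|)M(v_*)$. Each branching adds $|v_*|^2$ to $\sum|v|^2$. By the exponential Markov inequality, outside probability $Ce^{-l}$, the total branching rate with $i$ particles is at most $C_1i$ for all $l\le i<n$. The holding times are then at least $E_i/(C_1i)$, with $E_i$ independent standard exponentials. Finally,
$$\mathbf P\Big(\sum_{i=l}^{n-1}\frac{E_i}{C_1i}\le3\Big)\le e^{3C_1l}\prod_{i=l}^{n-1}\frac i{i+l}\le e^{3C_1l}(l/n)^{l/2}\le e^{-l}$$
for $\theta$ small. ∎

**Lemma 11.** Fix at most $2n$ particles at time $t$, and sample their rotations $R_j$, $j>t$. The probability that they are the leaves of a good tree containing a chain is $\lesssim\varepsilon^2$.

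*Proof.* Fix the particle that performs the chain and the time $j$. Freeze all rotations except this particle's $R_j$.

Its path before $j$ comes from a reduction of a subset of the leaves. The path of each partner, up to its contact with the chain, comes from a reduction of a subset not containing the chain particle. Fix these subsets and reductions, and the lifts of the partners to $\mathbb R^3$. There are $\lesssim1$ choices in all. We now have a fixed starting point and $q+1$ fixed straight obstacle paths, none depending on $R_j$.

Divide the successful values of $R_j$ into boundedly many classes, within which all $v_i,s_i,\omega_i$ vary by at most a small constant $\kappa'(\kappa)$. Compare two members of a class. Let $\delta$ denote differences and put $d_i=|\delta v_i|$. Let $\delta x_i(s)$ be the difference of the two $i$th straight lines, extended to all times. We prove by induction, for $0\le i\le q$, that
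$$|\delta x_i(s_i)|\le C\varepsilon d_i,\qquad|\delta v_i\cdot e_i|\le(C\varepsilon+\kappa')d_i.\tag{8}$$
For $i=0$ this holds because the starting point and the speed are fixed.

Assume (8), and subtract the two contact equations at the next obstacle. With $\tilde s=s_{i+1}+\delta s_{i+1}$, we get
$$\delta x_i(\tilde s)+u_{i+1}\delta s_{i+1}=-\varepsilon\,\delta\omega_{i+1},\qquad\delta x_i(\tilde s)=(\tilde s-s_i)\delta v_i+O(\varepsilon d_i).$$
The sum of the two normals is orthogonal to $\delta\omega_{i+1}$. Taking the scalar product with it gives $|\delta s_{i+1}|\le Cd_i$. By (7) and (8), the component of $\delta v_i$ orthogonal to $u_{i+1}$ has size at least $cd_i$. Projecting on $u_{i+1}^\perp$ therefore gives
$$d_i\le C\varepsilon|\delta\omega_{i+1}|.\tag{9}$$

Let $i<q$. The vector $v_i-v_{i+1}$ has direction $\omega_{i+1}$ and length at least $\kappa$. So $|\delta\omega_{i+1}|\le C(d_i+d_{i+1})$, and (9) yields
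$$d_i\le C\varepsilon\,d_{i+1}.$$
Continuity of the trajectories now gives $|\delta x_{i+1}(s_{i+1})|\le Cd_i\le C\varepsilon d_{i+1}$. Subtracting the two identities $(v_{i+1}-v_i)\cdot(v_{i+1}-w_{i+1})=0$ gives $|\delta v_{i+1}\cdot e_{i+1}|\le Cd_i+d_{i+1}^2$. This proves (8) for $i+1$.

At the last obstacle, (9) gives $d_q\le C\varepsilon$. Hence $d_0\le C\varepsilon^{q+1}$. In each class, $v_0$ thus lies in a spherical cap of radius $C\varepsilon^{q+1}$, and $|v_0|\ge\kappa^2/2$ by (7). Since $\sigma=\varepsilon^q$, the kick lands in this cap with probability at most $C\varepsilon^2$. ∎

Let $\mathcal F_t$ be generated by the initial positions, velocities and phases, and by the rotations $R_j$ with $j\le t$.

**Lemma 12.** At a grid time $t$, up to a negligible term, $E[\mathsf I(\phi_{t+}-\phi_t)(\eta_t)\mid\mathcal F_t]$ has variance at most
$$\mathsf N\varepsilon^{-o(1)}(e^{-cn}+C^n\varepsilon).$$

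*Proof.* Trees with more than $n+r_0$ leaves branched more than $r_0$ times in the last step. They are negligible by Lemma 7(2). The other trees of age greater than $\ell^2$ have $\Gamma\ge c\ell^2$, and are negligible by Lemma 9(3).

The remaining discarded trees have between $n$ and $n+r_0$ leaves. Split their sum as $f^{\rm none}+f^{\rm chain}$, according to whether they contain a chain. Both parts are tame.

By (6) and Lemma 10, $\|f^{\rm none}\|_2^2\le\mathsf N\varepsilon^{-o(1)}e^{-cn}$. Apply Lemma 6(1), and note that conditioning decreases variance.

The conditional expectation of $\mathsf If^{\rm chain}$ is $\mathsf I\tilde f$, where $\tilde f$ is the average of $f^{\rm chain}$ over the later rotations. The function $\tilde f$ is tame, and $\|\tilde f\|_\infty\lesssim\varepsilon^2$ by Lemmas 9(2) and 11. So $\|\tilde f\|_2^2\lesssim\mathsf N\varepsilon^2$, and Lemma 6(1) applies again. ∎

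## 8. One time step, and conclusion

Let $t<t'$ be consecutive grid times. Put $s_*=t'-t$ and $\phi=\phi_{t'-}$. Let $\Phi$ be the true hard-sphere flow over time $s_*$. There is no kick in $(t,t')$.

**Lemma 13.** Up to a negligible term, $\mathsf I\phi\circ\Phi-\mathsf I\mathcal W_{s_*}\phi$ has variance $\lesssim\mathsf N\varepsilon^{1/10}$.

*Proof.* Put $\psi=e^{-a}\phi$. Let $\psi'$ be the part of $\mathcal V_{s_*}\psi$ with at most $r_0$ branchings. By Lemma 7, it suffices to bound the variance of
$$X=\mathsf S\psi\circ\Phi-\mathsf S\psi'.$$
We bound $D_zX$ in $L^1(Q)$ and in $L^3(Q)$.

*The $L^1$ bound.* We use the Duhamel series of the BBGKY hierarchy ([14, 21]; see [4, §§2.2–2.3]). Applied to all initial measures with bounded density with respect to $P$, it gives $\mathsf S\psi\circ\Phi=\mathsf S\psi''$ almost surely. Here $\psi''d\lambda$ is obtained from $\psi\,d\lambda$ by the same signed backward branchings as in $\mathcal V_{s_*}$, with three changes:

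- $B$ has no cutoff;
- particles follow the hard-sphere flow between branchings;
- branchings that create an overlap are omitted.

The speeds in the support of $\psi$ are at most $V$. Conservation of energy and Gaussian integration then give Lanford's bound $\|\psi\|_1(CHV(n+r))^r/r!$ for the term with $r$ branchings. So the terms with $r>r_0$ contribute $\lesssim\varepsilon^{20}$ to $\int|\xi||\psi''|\,d\lambda$.

Configurations in the support of $\psi$ are singletons, or subsets of the leaves of retained trees. By the proof of Lemma 9(1), no further contact occurs in the backward evolution as long as the new branchings are admissible. On such histories the two series agree.

For any other history, consider its first inadmissible branching. The sum of absolute values of the histories before it is tame, by Lemma 7(1). The branching itself then has mass $\lesssim\mathsf N\varepsilon^{1/4}$, by Lemma 8(2). The at most $r_0$ later branchings contribute only a fixed polynomial in $n,V,|v_*|$. Hence
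$$\int|D_zX|\,dQ\le\mathsf N^{-1}\int|\xi|\,|\psi''-\psi'|\,d\lambda\lesssim\varepsilon^{1/4}.\tag{10}$$

*The $L^3$ bound.* Lemma 6(3) gives $\|D_z\mathsf S\psi'\|_{L^3(Q)}\lesssim1$. Let $d$ be the number of particles, including $z$, whose trajectories during the step differ between $\eta$ and $\eta z$. Put $Y(\eta)=\max_{y\in\eta}\mathsf S|\psi_y|(\eta\setminus y)$. Then
$$|D_z(\mathsf S\psi\circ\Phi)|\le d\,\big[Y(\Phi\eta)+Y(\Phi(\eta z))\big].$$
Lemma 6(3) with $p=1000$ gives $\|Y\|_{L^{1000}(P)}\lesssim\mathsf N^{1/1000}$. Under $Q$, the law of $\eta$ is at most $P$, and the law of $\eta z$ is $(|\eta|/\mathsf N)P$. By invariance of $P$ and Hölder's inequality, both terms in the bracket have $L^6(Q)$ norm $\lesssim\varepsilon^{-0.003}$.

To bound $d$, run both dynamics. Start with each particle in its own group, and merge two groups whenever their members collide in either dynamics. Only the group of $z$ contains differing trajectories.

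If $d>r_0$, consider the first group whose size $l$ exceeds $r_0$. Then $l\le2r_0$. Until it formed, its members evolved as if the other particles were absent, and they made $l-1$ mergers within time $H$. Integrate over relative positions as in Lemma 9(3). Each merger gives a factor $C_l\varepsilon^2H(\sum|v|^2)^{1/2}$. After Gaussian integration, this yields $Q(d>r_0)\le C_{r_0}\mathsf NH^{r_0}\le C_{r_0}\varepsilon^{27}$. Since $d\le|\eta|+1$, the norm $\|d\|_{L^6(Q)}$ is bounded.

Thus $\|D_zX\|_{L^3(Q)}\lesssim\varepsilon^{-0.003}$. Together with (10),
$$\int|D_zX|^2dQ\le\|D_zX\|_{L^1(Q)}^{1/2}\|D_zX\|_{L^3(Q)}^{3/2}\lesssim\varepsilon^{1/10}.$$
Now apply (5). ∎

**Lemma 14.** Up to a negligible term, $\mathsf I(\mathcal W_{s_*}\phi-\phi_{t+})$ has variance $\lesssim\mathsf N\varepsilon^{1/4}$.

*Proof.* Split $\mathcal A=\mathcal A^{\rm adm}+\mathcal A^{\rm bad}$ according to admissibility. On $(t,t')$, the definition of the trees gives
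$$-\partial_sf_s=(\mathcal D-\Sigma)f_s+\mathcal A^{\rm adm}\phi_s.$$
Put $\mathrm{res}_s=\mathbb Lh_s^V-(Lh_s)^V$. Duhamel's formula yields
$$\mathcal W_{s_*}\phi-\phi_{t+}=\int_t^{t'}\mathcal W_{s-t}\big[\mathrm{res}_s+\mathbb Kf_s+\mathcal A^{\rm bad}\phi_s\big]\,ds .$$
Terms with more than $r_0$ branchings during the step are negligible, as in Lemma 7(2). We may therefore restrict $f_s$ to degree at most $n+r_0$, where it is tame.

Call a tame function *small* if $\|\cdot\|_1\lesssim\mathsf N\varepsilon^{1/4}$ or $\|\cdot\|_\infty\lesssim\varepsilon^{1/4}$. Lemma 7(1) preserves smallness, and a small function has $\|\cdot\|_2^2\lesssim\mathsf N\varepsilon^{1/4}$. By Lemma 6(1), it is enough to check that the three sources give sums of small functions.

- The function $\mathrm{res}_s$ is tame by (2). It arises from the shift $\varepsilon\omega$ and from the velocity cutoffs, so $\|\mathrm{res}_s\|_1\lesssim\mathsf N\varepsilon^{1/2}$.
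- The integral of $\mathcal A^{\rm bad}\phi_s$ along free transport is tame by Lemma 7, and small by Lemma 8(2).
- The function $\mathbb Kf_s$ is tame. Its restriction to configurations with two points within $\varepsilon^{3/4}$ is small by (3). On the remaining configurations, note that $f_s(\xi^\circ y)\neq0$ forces $y$ to meet a path of $\mathcal T_s(\xi^\circ)$. Lemma 8(1) therefore gives $|\mathbb Kf_s|\lesssim\varepsilon^{1/4}$ there. ∎

**Proof of Proposition 5.** By (5), replacing $g$ and $h_T$ by $g^V$ and $h_T^V=\phi_T$ costs $\varepsilon^{1-o(1)}$. Put
$$F=\mathsf N^{-1/2}\big(\mathsf Sg^V(\eta_0)-E\,\mathsf Sg^V\big)\mathbf 1_{|\eta_0|\le10\mathsf N}.$$
The indicator changes this variable by a superpolynomially small amount in $L^2$. We have $E|F|^2\le C$ and $|F|\le\varepsilon^{-2}$. In particular, negligible terms have covariance $\lesssim\varepsilon^{18}$ with $F$.

Let $t<t'$ be consecutive grid times. Kicks preserve $m$, so composition with a kick commutes with $\mathsf I$. If $t'$ is an integer, then
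$$\mathsf I\phi_{t'}(\eta_{t'})-\mathsf I\phi_{t'-}(\eta_{t'-})$$
involves only the one-particle part. Its variance is at most $2\mathsf N\varepsilon^2$, by (2) and (5). If $t'$ is not an integer, this difference vanishes.

Lemmas 13 and 14 compare $\mathsf I\phi_{t'-}(\eta_{t'-})$ with $\mathsf I\phi_{t+}(\eta_t)$. Since $F$ is $\mathcal F_t$-measurable, Lemma 12 controls the passage to $\mathsf I\phi_t(\eta_t)$. Each $\eta_t$ has law $P$, so the Cauchy–Schwarz inequality gives
$$\mathsf N^{-1/2}\big|\operatorname{Cov}\big(F,\mathsf I\phi_{t'}(\eta_{t'})-\mathsf I\phi_t(\eta_t)\big)\big|\le\varepsilon^{-o(1)}\big(C^n\varepsilon^{1/20}+e^{-cn}\big).$$

The constants $C,c$ depend only on $q$. Choose $c_0$ so that $C^n\le\varepsilon^{-1/40}$ in all the estimates above, and then take $b=\frac13\min(1/40,cc_0)$. Each step costs $\varepsilon^{3b-o(1)}$. There are $O((1+T-t)\varepsilon^{-b})$ steps between a grid time $t$ and $T$. Therefore
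$$\big|\mathcal C-\mathsf N^{-1/2}\operatorname{Cov}(F,\mathsf I\phi_t(\eta_t))\big|\le(1+T-t)\,\varepsilon^{2b-o(1)}.$$

For part 1, take $t=0$ and use Lemma 6(2), noting that the one-particle part of $\phi_0$ is $h_0^V$. For part 2, the hypothesis and (6) give $\|\phi_t\|_2^2\lesssim\mathsf N\varepsilon^2$. Lemma 6(1) then gives $\operatorname{Var}(\mathsf I\phi_t)\lesssim\mathsf N\varepsilon$, which completes the proof. ∎
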